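\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\def\tb{\operatorname{tb}}
\def\ord{\operatorname{ord}}
\def\Po{\mathcal P}
\def\lc{{\prec}}
\def\rc{{\succ}}
\def\s{\sigma}

\title{SLICE SURFACES AND RULINGS\\
(EQUALITY IN THE SLICE BOUND FOR THE MODULUS OF QUASIPOSITIVITY)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The modulus of quasipositivity $q(K)$ of a knot, which is also its maximal
Thurston--Bennequin number, has upper bounds of two kinds. Those of the first
kind are read off from link polynomials. The second is $2g_4(K)-1$, where $g_4$
is the smooth slice genus. We prove that the second bound is never attained
unless the first is: a Legendrian knot with $\tb=2g_4-1$ has an oriented normal
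ruling of genus $g_4$, and hence an augmentation of its contact homology.
Augmentations were known to arise from exact Lagrangian fillings; it turns out
that a smooth surface of the same genus is enough. In particular, every smoothly
slice Legendrian knot with $\tb=-1$ has a graded augmentation. The proof bounds
the extreme part of the Khovanov--Rozansky homology of an arbitrary Legendrian
link by its rulings. There are applications to a conjecture of Hayden \& Sabloff,
to concordance, and to Whitehead doubles. Whether such knots actually have
Lagrangian fillings is not decided here.
\end{abstract}

\section{Review of Background Material}

Links are oriented and lie in $S^3$. Surfaces and concordances are smooth and
oriented, and $g_4(K)$ is the least genus of a surface in $D^4$ bounded by the
knot $K$. The least exponent of $v$ in a Laurent polynomial is denoted by
$\ord_v$.

\subsection{Fronts and the Modulus of Quasipositivity}

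A \emph{column} is a finite stack of oriented horizontal strands, numbered from
the top. Two of its strands are \emph{parallel} if they point the same way, and
\emph{antiparallel} otherwise. A \emph{word} is a tangle diagram which passes
from column to column, left to right, by the following letters:
\begin{itemize}
\item[$\lc_i$] a left cusp, which creates antiparallel strands $i,i+1$;
\item[$\rc_i$] a right cusp, which joins antiparallel strands $i,i+1$;
\item[$\s_i$] the crossing of strands $i,i+1$ with the descending strand in
front (positive if the strands are parallel, negative if not);
\item[$\tau_i$] the negative crossing of strands $i,i+1$.
\end{itemize}
Thus $\tau_i=\s_i$ on antiparallel strands and $\tau_i=\s_i^{-1}$ on parallel
ones. Orientations are part of a word, although the notation omits them. A
\emph{left word} starts with the empty column, and a \emph{closed word} also ends
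with it. For a closed word $D$ put
\[
\tb(D):=\operatorname{writhe}(D)-(\text{number of right cusps of }D).
\]

A \emph{front} is a closed word that can be written without the letters $\tau_i$.
Fronts are the generic diagrams of Legendrian links, and $\tb$ is then the
Thurston--Bennequin number. The link of a front $D$ is the closure of some braid
$\beta\in B_n$ whose exponent sum satisfies $e(\beta)-n\ge\tb(D)$ \cite{Be}.

The \emph{modulus of quasipositivity} $q(K)$ is the greatest $f$ for which the
$f$-framed annulus $A(K,f)$ is quasipositive \cite{R92}. It equals the maximum of
$\tb$ over the fronts of $K$, and it obeys the \emph{slice bound}
\begin{equation}\label{slice}
q(K)\le 2g_4(K)-1
\end{equation}
(\cite{R95}; the case $g_4=0$ is in \cite{R92}).

\subsection{Rulings}

A \emph{matching} $\pi$ is a column together with a partition of its strands into
antiparallel pairs, called \emph{chords}. Chords $\{a,b\}$ and $\{c,d\}$
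\emph{interlace} if they can be labelled so that $a<c<b<d$. If $\{i,i+1\}$ is not
a chord, let $s_i\pi$ be the result of exchanging strands $i$ and $i+1$, along
with their orientations. This changes whether the two chords concerned interlace,
and affects no other pair of chords.

A \emph{ruling} $\rho$ of a front is a choice of a matching on each of its columns
such that:
\begin{enumerate}
\item[(i)] at $\lc_i$, the chord $\{i,i+1\}$ is inserted;
\item[(ii)] at $\rc_i$, the pair $\{i,i+1\}$ is a chord, and is deleted;
\item[(iii)] at $\s_i$, the pair $\{i,i+1\}$ is not a chord, and either $\pi$
becomes $s_i\pi$ or $\pi$ is unchanged. The second alternative, a \emph{switch},
is allowed only if the two strands are parallel and their chords do not interlace.
\end{enumerate}
These are the oriented (or $2$-graded) normal rulings of \cite{CP,Fu}. Let
$s(\rho)$ be the number of switches, $r$ the number of right cusps, and
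$j(\rho):=s(\rho)-r$. The chords sweep out $r$ disks. Joining these by a band at
each switch gives an abstract oriented surface of Euler characteristic $-j(\rho)$
whose boundary is the link. For a knot, then, $j(\rho)=2g-1$ for some $g\ge0$,
the \emph{genus} of $\rho$.

A Legendrian knot with a ruling has a $2$-graded augmentation of its
Chekanov--Eliashberg algebra \cite{Fu}. The augmentation can be taken to be
$\mathbb Z$-graded if the ruling is \emph{graded}, that is, if some integer Maslov
potential agrees on the two strands at every switch.

\subsection{Link Polynomials}

As in \cite{R92}, the oriented (HOMFLY) polynomial is normalized by $P_O=1$ and
$P_{L_+}=vzP_{L_0}+v^2P_{L_-}$. For a knot, $R_K(v):=P_K(v,0)$.

\begin{theorem}[\cite{Mo,FW}]\label{MFW}
If $\beta\in B_n$, then $\ord_vP_{\widehat\beta}\ge e(\beta)-n+1$.
\end{theorem}

This gives the \emph{polynomial bounds}
\begin{equation}\label{poly}
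q(K)\le\ord_vP_K-1\le\ord_vR_K-1 .
\end{equation}
The Kauffman polynomial $F_K$ gives a third, $q(K)\le-1-\deg_aF_K$.

\begin{theorem}[\cite{Ru}]\label{Ruth}
If $D$ is a front of $L$, the coefficient of $v^{\tb(D)+1}$ in $P_L$ is
$\sum_\rho z^{j(\rho)+1}$, summed over the rulings of $D$. If $L$ is a knot and
$D$ has a ruling, then also $\tb(D)=-1-\deg_aF_L$.
\end{theorem}

\subsection{Link Homology}

For $N\ge2$, let $\Po_N(L)\in\mathbb N[t^{\pm1},y^{\pm1}]$ be the Poincar\'e
polynomial of the unreduced $\mathfrak{sl}_N$ homology of Khovanov \& Rozansky
\cite{KR}, with complex coefficients. Here $t$ records the homological degree and
$y$ the quantum degree. A split unknot multiplies $\Po_N$ by
$y^{1-N}+y^{3-N}+\dots+y^{N-1}$, and the empty link has $\Po_N=1$. The Euler
characteristic of a non-empty link is
\begin{equation}\label{euler}
\Po_N(L)|_{t=-1}=(v^{-1}-v)z^{-1}P_L(v,z)\quad\text{at } v=y^N,\ z=y^{-1}-y .
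\end{equation}

The homology is that of a cube of resolutions, in which each crossing is replaced
by its oriented smoothing or by a wide edge. A completely resolved diagram
contributes a graded vector space in homological degree $0$. If $L_\times$ is the
diagram with a wide edge at one crossing, the complexes of $L_+$ and $L_-$ are the
mapping cones
\begin{equation}\label{cones}
\big[\,y^{N-1}L_0\to t\,y^{N}L_\times\,\big],\qquad
\big[\,t^{-1}y^{-N}L_\times\to y^{1-N}L_0\,\big].
\end{equation}
These formulas fix our grading conventions.

\begin{theorem}[\cite{Wu09,Lo09,Lo12}]\label{sN}
There is a homomorphism $s_N$ from the knot concordance group to $\mathbb Z$ such
that $|s_N(K)|\le2(N-1)g_4(K)$ and the monomial $t^0y^{s_N(K)-N+1}$ occurs in
$\Po_N(K)$.
\end{theorem}

For a positive knot of genus $g$ one has $s_N=2(N-1)g$ \cite{Le}.

Inequalities between polynomials or series will always be meant coefficient by
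coefficient. Put
\[
Z:=y+t^{-1}y^{-1},\qquad E:=ty\,(1+y^2+y^4+\cdots).
\]

\begin{lemma}\label{skein}
For every skein triple,
\begin{align*}
\Po_N(L_+)&\le (ty^N)^{2}\,\Po_N(L_-)+(ty^N)\,Z\,\Po_N(L_0),\\
\Po_N(L_-)&\le (ty^N)^{-2}\,\Po_N(L_+)+(ty^N)^{-1}\,tZ\,\Po_N(L_0).
\end{align*}
\end{lemma}

\begin{proof}
With the evident abbreviations, the long exact sequences of (\ref{cones}) give
\begin{align*}
\Po_+&\le y^{N-1}\Po_0+ty^N\Po_\times, &
\Po_\times&\le ty^N\Po_-+y\,\Po_0,\\
\Po_-&\le y^{1-N}\Po_0+t^{-1}y^{-N}\Po_\times, &
\Po_\times&\le t^{-1}y^{-N}\Po_++y^{-1}\Po_0 .
\end{align*}
In each row, substitute the second inequality into the first.
\end{proof}

\begin{lemma}[cf.\ \cite{Wu08}]\label{braid}
For $\beta\in B_n$ there is a constant $C$ such that
$\ord_y\Po_N(\widehat\beta)\ge N(e(\beta)-n)-C$ for all $N$.
\end{lemma}

\begin{proof}
Fix a braidword for $\beta$. The graded dimension of a complete resolution of its
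closure is its Euler characteristic $\chi$. By (\ref{cones}),
$\chi(L_\times)=y^{-1}\chi(L_0)-y^{-N}\chi(L_+)$. So this graded dimension is a
sum of terms $\pm y^{m}y^{-Ne(\beta')}\chi(\widehat{\beta'})$ with $\beta'\in B_n$,
where the list of pairs $(m,\beta')$ does not depend on $N$. By (\ref{euler}) and
Theorem~\ref{MFW}, each term has order at least $-Nn-C'$. In the cube, every
resolution is shifted by at least $Ne(\beta)$ minus the number of crossings.
\end{proof}

\section{Standard Words}

\subsection{Summary of Results}

We single out the part of $\Po_N$ which lies near the degree $N\tb$, and regard
two tangles as equivalent if this part cannot tell them apart. We then attach to
every matching $\pi$ a tangle $T_\pi$ having only negative crossings. It is well
defined up to equivalence, and it becomes null when two strands from different
chords are joined by a cusp (Proposition~\ref{standard}). This vanishing is what
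makes it possible to compute without cancellation in the next section.

\subsection{Equivalence of Words}

For a closed word $D$ with link $L$, put
\[
Q_N(D):=(ty^N)^{-\tb(D)}\,\Po_N(L).
\]
Suppose that the links of $D_+,D_0,D_-$ form a skein triple and that
$\tb(D_+)=\tb(D_0)+1=\tb(D_-)+2$. Then Lemma~\ref{skein} reads
\begin{equation}\label{Qskein}
Q_N(D_+)\le Q_N(D_-)+Z\,Q_N(D_0),\qquad
Q_N(D_-)\le Q_N(D_+)+tZ\,Q_N(D_0).
\end{equation}
We use two kinds of such triples $(D_+,D_0,D_-)$:
\begin{align}
&(X\s_iY,\ XY,\ X\tau_iY)&&\text{on parallel strands,}\label{par}\\
&(XY,\ X\rc_i\lc_iY,\ X\tau_i\tau_iY)&&\text{on antiparallel strands.}\label{anti}
\end{align}
In (\ref{anti}), changing the second crossing of $\tau_i\tau_i$ undoes the clasp,
while smoothing it gives $\rc_i\lc_i$ with a kink.

\begin{lemma}\label{bounded}
For each closed word $D$, $\ord_yQ_N(D)$ is bounded below independently of $N$.
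\end{lemma}

\begin{proof}
For a front this follows from Lemma~\ref{braid} and the braid of \cite{Be}
recalled in \S1.1. In general, use (\ref{Qskein}), (\ref{par}) and induction on
the number of letters $\tau_i$ on parallel strands.
\end{proof}

For sequences $A=(A_N)$ and $B=(B_N)$ of series with non-negative coefficients,
write $A\preceq B$ if there is a constant $C$ such that, for every $N$, the
inequality $A_N\le B_N$ holds in all degrees in $y$ less than $N-C$. This relation
is transitive, and is preserved by addition and by multiplication by $t$, $Z$ or
$E$.

Call two left words $X,X'$ with the same last column \emph{equivalent},
$X\sim X'$, if $Q(XY)\preceq Q(X'Y)\preceq Q(XY)$ for every word $Y$ which closes
them. Call $X$ \emph{null}, $X\sim0$, if $Q(XY)\preceq0$ for every such $Y$. Both
relations persist when letters are added on the right.

\begin{lemma}\label{rules}
\begin{enumerate}
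\item[(a)] Left words which are isotopic as tangles, and have the same writhe and
the same number of right cusps, are equivalent. In particular
$X\lc_i\tau_{i+1}\sim X\lc_{i+1}\tau_i$ and
$X\tau_{i+1}\rc_i\sim X\tau_i\rc_{i+1}$.
\item[(b)] A left word which contains a kink, $\lc_i\tau_i$ or $\tau_i\rc_i$, or a
zigzag, $\lc_{i\pm1}\rc_i$, is null.
\item[(c)] If strands $i,i+1$ at the end of $X$ are antiparallel and
$X\rc_i\sim0$, then $X\tau_i\tau_i\sim X$.
\item[(d)] If they are parallel, $XX'\sim0$, and $X\tau_iX'\sim0$, then
$X\tau_i\tau_iX'\sim0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first statement of (a) is immediate. In each of the two special cases, both
sides show one strand crossing a cusped arc once, negatively, so they are the same
planar diagram.

Removing a kink or a zigzag from a closed word $D$ gives a closed word $D'$ for
the same link with $\tb(D')=\tb(D)+1$. Then $Q_N(D)=ty^NQ_N(D')$, and (b) follows
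from Lemma~\ref{bounded}.

For (c), apply both inequalities (\ref{Qskein}) to (\ref{anti}). For (d), apply
the second one to (\ref{par}) at the second letter $\tau_i$, and cancel
$\tau_i\s_i$ by (a).
\end{proof}

\subsection{Descents and Standard Words}

The \emph{length} $\ell(\pi)$ of a matching is the number of its chords plus the
number of its interlacing pairs of chords. There are two kinds of \emph{descent}
of $\pi$.
\begin{itemize}
\item If $\{i,i+1\}$ is a chord, then $i$ is a \emph{cusp descent}. Let $\pi_i$ be
the result of deleting this chord, and put $x_i:=\lc_i$.
\item If the chords through $i$ and $i+1$ interlace, then $i$ is a \emph{crossing
descent}. Put $\pi_i:=s_i\pi$ and $x_i:=\tau_i$.
\end{itemize}
In both cases $\ell(\pi_i)=\ell(\pi)-1$.

\begin{lemma}\label{descents}
For each chord $\{a<b\}$ there is a descent $i$ with $a\le i<b$. If $\pi$ has
exactly one descent, it is a cusp descent.
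\end{lemma}

\begin{proof}
Let $\{a'<b'\}$ be a shortest chord contained in $[a,b]$. Either $b'=a'+1$, or the
chord through $a'+1$ leaves $[a',b']$ and so interlaces $\{a',b'\}$. In either
case $a'$ is a descent.

Now let $p$ be the only descent. Then every chord $\{a<b\}$ has $a\le p<b$. For
$i<p$ the chords through $i$ and $i+1$ do not interlace, so the second lies inside
the first. The innermost chord is therefore $\{p,p+1\}$.
\end{proof}

Define \emph{standard words} recursively. The empty word is standard for the empty
matching. A standard word for any other $\pi$ is a word $Wx_i$, where $i$ is a
descent of $\pi$ and $W$ is standard for $\pi_i$. By Lemma~\ref{descents}, every
matching has one.

\begin{proposition}\label{standard}
Let $\pi$ be a matching.
\begin{enumerate}
\item[(A)] All standard words for $\pi$ are equivalent. We write $T_\pi$ for any
of them.
\item[(B)] If strands $i,i+1$ are antiparallel and lie on different chords, then
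$T_\pi\rc_i\sim0$, and consequently $T_\pi\tau_i\tau_i\sim T_\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
The last assertion follows from the one before it by Lemma~\ref{rules}(c). Assume
(A) and (B) for all matchings of length less than $\ell$. We prove (A), and then
(B), for those of length $\ell$.

\smallskip\noindent\emph{Proof of} (A).
We must show that $T_{\pi_i}x_i\sim T_{\pi_k}x_k$ for any two descents $i<k$ of
$\pi$. We use induction on $k-i$.

\emph{Case 1: $k=i+1$.} A descent adjacent to a cusp descent is impossible, so both
are crossing descents. If $\{i,i+2\}$ is a chord, let $\pi'$ be the result of
deleting it. The two words are then equivalent to $T_{\pi'}\lc_{i+1}\tau_i$ and
$T_{\pi'}\lc_i\tau_{i+1}$, and Lemma~\ref{rules}(a) applies.

Otherwise $i,i+1,i+2$ lie on three chords. Read cyclically, starting after $i+2$,
their partners come in the same order as $i,i+1,i+2$, so the chords interlace in
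pairs. Let $\pi'$ be obtained by reversing the order of these three strands, and
put $W:=T_{\pi'}$, $a:=\tau_i$, $b:=\tau_{i+1}$. We must prove that
\[
Waba\sim Wbab .
\]
Of two strands crossing negatively, the descending one is in front exactly when
they are antiparallel. Hence the three strands of $aba$ are linearly ordered from
front to back, and $aba$ is isotopic to $bab$, unless their orientations
alternate.

Suppose that they do alternate at the end of $W$. They do not alternate at the end
of $Wa$, so $Wa(aba)b\sim Wa(bab)b$. Since $Waa\sim W$ by (B) for $\pi'$, this says
that
\[
Wbab\sim (Waba)\,bb .
\]
By Lemma~\ref{rules}(c), it remains to show that $Waba\,\rc_{i+1}$ is null. By
Lemma~\ref{rules}(a) this word is equivalent to $Wa\,bb\,\rc_i$, in which $bb$ is
on parallel strands. Now $Wa\,\rc_i$ contains a kink, and by (B) for $\pi'$,
\[
Wab\,\rc_i\sim Waa\,\rc_{i+1}\sim W\rc_{i+1}\sim0 .
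\]
So $Wa\,bb\,\rc_i$ is null by Lemma~\ref{rules}(d).

\emph{Case 2: $k\ge i+2$.} Unless $i$ and $k$ are crossing descents for one and the
same pair of chords, each remains a descent when the other is undone. Both words
are then equivalent to a standard word followed by the same two distant letters,
in the two possible orders, and Lemma~\ref{rules}(a) applies.

In the remaining situation the two chords are $\{i,k\}$ and $\{i+1,k+1\}$. By the
induction on $k-i$, it is enough to find a descent strictly between $i$ and $k$.
If $k=i+2$, then $i+1$ is one. If $k>i+2$, consider the chord through $i+2$. Either
it lies in $[i+2,k-1]$, and Lemma~\ref{descents} provides the descent, or it
interlaces $\{i+1,k+1\}$, and $i+1$ is a descent.

\smallskip\noindent\emph{Proof of} (B).
Suppose that $T_\pi\rc_i$ is a counterexample, with $i$ as large as possible among
all counterexamples of length $\ell$. Let $k$ be any descent of $\pi$. By (A),
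$T_\pi\rc_i\sim T_{\pi_k}x_k\rc_i$.

If $|k-i|\ge2$, the cusp can be moved to the left of $x_k$, and the word is null
by (B) for $\pi_k$. If $k=i$, the word contains a kink. If $k=i\pm1$ is a cusp
descent, it contains a zigzag. So none of these occurs.

Suppose next that $k=i+1$ is a crossing descent, and put $\pi':=s_{i+1}\pi$. Then
\[
T_\pi\rc_i\sim T_{\pi'}\tau_{i+1}\rc_i\sim T_{\pi'}\tau_i\rc_{i+1}.
\]
Name the strands $i,i+1,i+2$ of $\pi'$ by $\xi,\eta,\xi'$. The cusp joins $\xi$ to
$\xi'$, and neither $\xi$ nor $\eta$ lies on the chord of $\xi'$. There are three
possibilities.
\begin{itemize}
\item The strands $\xi,\eta$ form a chord. Then $T_{\pi'}\tau_i$ is equivalent to a
word with a kink.
\item Their chords are distinct and do not interlace. Then $T_{\pi'}\tau_i$ is
standard for a matching of length $\ell$, and $T_{\pi'}\tau_i\rc_{i+1}\sim0$ by the
maximality of $i$.
\item Their chords interlace. Put $\pi'':=s_i\pi'$. The word is equivalent to
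$T_{\pi''}\tau_i\tau_i\rc_{i+1}$, and $T_{\pi''}\rc_{i+1}\sim0$ by (B) for $\pi''$.
If $\xi,\eta$ are antiparallel, then $T_{\pi''}\tau_i\tau_i\sim T_{\pi''}$, so the
word is null. If they are parallel, then
$T_{\pi''}\tau_i\rc_{i+1}\sim T_{\pi'}\rc_{i+1}\sim0$ by (B) for $\pi'$, and the
word is null by Lemma~\ref{rules}(d).
\end{itemize}
Each is a contradiction. Therefore the only descent of $\pi$ is a crossing descent
at $i-1$, contrary to Lemma~\ref{descents}.
\end{proof}

\section{Upper Bounds for Link Homology}

This section contains the basic estimate (Theorem~\ref{estimate}). It holds for
every Legendrian link, and lifts Theorem~\ref{Ruth} from polynomials to homology.

\begin{theorem}\label{estimate}
Let $D$ be a front with $r$ right cusps. Then
\[
Q(D)\preceq\sum_\rho Z^{s(\rho)}E^{r}
=\sum_\rho (ty)^{-j(\rho)}\,\frac{(1+ty^2)^{s(\rho)}}{(1-y^2)^{r}},
\]
where $\rho$ runs through the rulings of $D$.
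\end{theorem}

\begin{proof}
Write $D=XY$. Rulings of the left word $X$ are defined by the same rules (i)--(iii)
as for a front; let $\pi(\rho)$ denote the last matching of such a ruling. Let
$r(X)$ be the number of right cusps of $X$. We claim that
\begin{equation}\label{sweep}
Q(D)\preceq\sum_{\rho\text{ a ruling of }X}Z^{s(\rho)}E^{r(X)}\,Q(T_{\pi(\rho)}Y).
\end{equation}
This is trivial when $X$ is empty, and it is the theorem when $Y$ is empty. It
remains to see what happens when one letter is moved from $Y$ to the end of
$T_\pi$. We use Proposition~\ref{standard} throughout.

\emph{The letter $\lc_i$.} The word $T_\pi\lc_i$ is standard for the matching
prescribed by rule (i).

\emph{The letter $\rc_i$.} If $\{i,i+1\}$ is not a chord, $T_\pi\rc_i$ is null. If
it is a chord, then $T_\pi\rc_i\sim T_{\pi_i}\lc_i\rc_i$. The split unknot
$\lc_i\rc_i$ multiplies $Q_N$ by $ty(1+y^2+\dots+y^{2N-2})\le E$. This is rule
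(ii).

\emph{The letter $\s_i$.} There are four cases.
\begin{itemize}
\item If $\{i,i+1\}$ is a chord, then $T_\pi\s_i\sim T_{\pi_i}\lc_i\tau_i\sim0$.
\item If the two chords interlace, then
$T_\pi\s_i\sim T_{s_i\pi}\tau_i\s_i\sim T_{s_i\pi}$. The last step is an isotopy
for parallel strands, and is Proposition~\ref{standard}(B) for antiparallel ones.
\item If the chords are distinct and do not interlace, and the strands are
antiparallel, then $T_\pi\s_i=T_\pi\tau_i$ is standard for $s_i\pi$.
\item If the chords do not interlace and the strands are parallel, then
(\ref{Qskein}) and (\ref{par}) give
$Q(T_\pi\s_iY')\preceq Q(T_{s_i\pi}Y')+Z\,Q(T_\pi Y')$ for every closing word $Y'$.
\end{itemize}
This is rule (iii), with a factor $Z$ for a switch. So (\ref{sweep}) follows by
induction on the number of letters of $X$.
\end{proof}

Lemma~\ref{bounded} is the homological bound for the Thurston--Bennequin number
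(cf.\ \cite{Wu08}). That bound is at least as strong as the bound from $P_L$, since
homology can be non-zero where the Euler characteristic vanishes. Nevertheless the
two are attained by exactly the same fronts.

\begin{corollary}\label{order}
Let $D$ be a front of $L$. If $D$ has no ruling, there is a constant $C$ such that
$\ord_y\Po_N(L)\ge N(\tb(D)+1)-C$ for all $N$. If $D$ has a ruling, then
$\ord_y\Po_N(L)=N\tb(D)-\max_\rho j(\rho)$ for all large $N$.
\end{corollary}

\begin{proof}
Both lower bounds come from Theorem~\ref{estimate}. By (\ref{euler}) and
Theorem~\ref{Ruth}, the Euler characteristic of $L$ agrees with
$y^{N\tb(D)}\sum_\rho(y^{-1}-y)^{j(\rho)}$ in all degrees less than
$N(\tb(D)+1)-C'$, for some constant $C'$. This gives the upper bound.
\end{proof}

\noindent\textbf{Historical remark.} Theorem~\ref{estimate} was suggested by the
stratification of augmentation varieties by rulings, due to Henry \& Rutherford
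\cite{HR}, and by the work of Shende, Treumann \& Zaslow \cite{STZ}, who relate
such varieties to Khovanov--Rozansky homology for positive braid closures. No such
identification is used above. Sweeping a front while recording a matching goes
back to \cite{CP}, and the decategorified theory of Legendrian tangles is developed
in \cite{Ru,Ha}. The proof of Proposition~\ref{standard}(A) is patterned on the
usual proof of Matsumoto's theorem on reduced words.

\section{Equality in the Slice Bound}

\subsection{Summary of Results}

An exact Lagrangian filling of a Legendrian knot forces equality in (\ref{slice})
\cite{Ch}. By a count of holomorphic disks it also produces an augmentation
\cite{EHK}, and therefore a ruling \cite{FI,Sa}. We show that equality in
(\ref{slice}) is by itself enough to produce a ruling, whose genus is moreover that
of the surface (Theorem~\ref{main}). We then draw consequences for polynomial
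bounds and for concordance.

\subsection{Rulings from Smooth Surfaces}

\begin{proposition}\label{sNsharp}
Let $D$ be a front of a knot $K$. If $s_N(K)\le(N-1)(\tb(D)+1)$ for infinitely many
$N$, then $D$ has a ruling $\rho$ with $j(\rho)=\tb(D)$.
\end{proposition}

\begin{proof}
Put $b:=\tb(D)$. For each such $N$, Theorem~\ref{sN} shows that $\Po_N(K)$ contains
a monomial $t^0y^m$ with $m\le(N-1)b$. So $Q_N(D)$ contains a monomial $t^{-b}y^k$
with $k\le-b$. When $N$ is large, Theorem~\ref{estimate} shows that this monomial
occurs in the summand of some ruling $\rho$. With $j:=j(\rho)$, it follows that
\[
t^{-b}y^k=t^{\mu-j}\,y^{2\mu+2\nu-j}\qquad\text{for some integers }\mu,\nu\ge0 .
\]
The exponent of $t$ gives $j=b+\mu$. The exponent of $y$ then gives
$k=\mu+2\nu-b$. Since $k\le-b$, we have $\mu=0$ and $j=b$.
\end{proof}

\begin{theorem}\label{main}
Let $K$ bound a smooth surface of genus $g$ in $D^4$. Then every front of $K$ with
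$\tb=2g-1$ has a ruling of genus $g$. In particular, its Chekanov--Eliashberg
algebra has an augmentation.
\end{theorem}

\begin{proof}
By Theorem~\ref{sN}, $s_N(K)\le2(N-1)g=(N-1)(\tb+1)$ for all $N$. Apply
Proposition~\ref{sNsharp}.
\end{proof}

\begin{corollary}\label{both}
If $q(K)=2g-1$, where $g=g_4(K)$, then
\[
q(K)=\ord_vP_K-1=-1-\deg_aF_K ,
\]
and the coefficient of $v^{2g}z^{2g}$ in $P_K$ is positive.
\end{corollary}

\begin{proof}
Combine Theorems~\ref{main} and \ref{Ruth}.
\end{proof}

\begin{remark}
The slice bound can be strictly smaller than $\ord_vP_K-1$, by Stoimenow's
counterexample to a conjecture of Morton \cite{St}. Corollary~\ref{both} shows that
for every such knot the slice bound is not attained either.
\end{remark}

Hayden \& Sabloff \cite{HS} conjectured that a knot has an exact orientable
Lagrangian filling if and only if it is quasipositive and $q(K)=\ord_vP_K-1$. The
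polynomial can be removed from this conjecture.

\begin{corollary}
For a quasipositive knot $K$, $q(K)=\ord_vP_K-1$ if and only if $q(K)=2g_4(K)-1$.
\end{corollary}

\begin{proof}
A quasipositive braid $\beta\in B_n$ with closure $K$ has $e(\beta)-n=2g_4(K)-1$
\cite{R93}. So $\ord_vP_K\ge2g_4(K)$ by Theorem~\ref{MFW}, and ``only if'' follows
from (\ref{slice}). The converse is Corollary~\ref{both}.
\end{proof}

\subsection{Concordance}

\begin{corollary}
If $K$ is concordant to a negative knot of genus $g>0$, then $q(K)\le-2g-2$.
\end{corollary}

\begin{proof}
Otherwise, after adding zigzags if necessary, $K$ has a front with $\tb=-2g-1$.
Since $s_N(K)=-2(N-1)g$, Proposition~\ref{sNsharp} gives a ruling with
$j=-2g-1$. But a ruling of a knot has $j\ge-1$.
\end{proof}

Rulings also pass along smooth ribbon concordances, as they do along Lagrangian
ones \cite{CNS}.

\begin{corollary}
Let $D_0,D_1$ be fronts of knots $K_0,K_1$, and suppose that there is a concordance
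from $K_0$ to $K_1$ built from births and saddles only. If $D_0$ has a ruling of
genus $g$, then $\tb(D_1)\le\tb(D_0)$. If equality holds, then $D_1$ has a ruling of
genus at least $g$.
\end{corollary}

\begin{proof}
Such a concordance induces a grading-preserving injection on $\mathfrak{sl}_N$
homology \cite{Ka}, so $\ord_y\Po_N(K_1)\le\ord_y\Po_N(K_0)$. Apply
Corollary~\ref{order} to both fronts and let $N$ be large.
\end{proof}

\section{The Modulus of Quasipositivity of a Slice Knot}

It is shown in \cite{R92} that a slice knot has $q(K)\le-1$. We can now say a good
deal about the case of equality.

\begin{theorem}\label{slicecase}
Let $K$ be a slice knot with $q(K)=-1$. Then every front of $K$ with $\tb=-1$ has a
graded ruling of genus $0$, and hence a $\mathbb Z$-graded augmentation. Moreover
$R_K$ is a polynomial in $v$ with positive constant term, so both bounds
(\ref{poly}) are attained.
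\end{theorem}

\begin{proof}
Theorem~\ref{main} gives a ruling of genus $0$, and Theorem~\ref{Ruth} and
(\ref{poly}) give the statement about $R_K$. The disks and switches of this ruling
are the vertices and edges of a tree. Give the lower edge of each disk an integer
potential, and its upper edge that integer plus one. Because the graph is a tree,
the integers can be chosen so that the two potentials agree at every switch. They
then form a Maslov potential on the front, for which the ruling is graded.
\end{proof}

Let $W(K,f)$ be the $f$-twisted Whitehead double of $K$ with positive clasp. It is
not slice when $f\le q(K)$ \cite{R93,R95}. The range extends by one step whenever
the bound $q(K)\le\ord_vR_K-1$ of \cite{R92} fails to be sharp.

\begin{corollary}
If $f\le q(K)+1$ and $f<\ord_vR_K$, then $W(K,f)$ is not slice. In particular, if
$q(K)=-1$ and $R_K(0)=0$, the untwisted positive double of $K$ is not slice.
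\end{corollary}

\begin{proof}
Take a front of $K$ with $\tb=f-1$. Together with an oppositely oriented vertical
translate, it forms a front of $\partial A(K,f-1)$ with $\tb=0$. Inserting
$\s_i\s_i$ between the two copies gives a front of $\partial A(K,f)$ with $\tb=-2$.
Inserting next the clasp $\lc_{i+1}\s_i\s_{i+2}\rc_{i+1}$ gives a front of $W(K,f)$
with $\tb=-1$.

Changing a crossing of the clasp gives the unknot, and smoothing it gives
$\partial A(K,f)$. By \cite{R92}, the value of $zP_{\partial A(K,f)}$ at $z=0$ is
$(v^{-1}-v)v^{-2f}R_K(v)^2$. Hence
\[
R_{W(K,f)}(v)=v^2+(1-v^2)\,v^{-2f}R_K(v)^2 ,
\]
which has no constant term when $f<\ord_vR_K$. If $W(K,f)$ were slice, it would
have $q=-1$, contradicting Theorem~\ref{slicecase}.
\end{proof}

\begin{remark}
Cornwell, Ng \& Sivek \cite{CNS} asked whether every slice knot with $q(K)=-1$
bounds a Lagrangian disk. Related conjectures are studied by Breen \& Zupan
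\cite{BZ}, and the equality case of Bennequin's inequality for Seifert surfaces has
been settled by Iida \& Suzuki \cite{IS}. Theorem~\ref{slicecase} falls short of
answering the question of \cite{CNS}: the disks of the ruling may clasp one another,
and we do not know how to remove the clasps. It does show that a counterexample
cannot be recognized by the absence of rulings or augmentations, or by the
vanishing of Legendrian contact homology.
\end{remark}

\end{document}
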